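\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\LG}{{}^LG}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\cre}{cre}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
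\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\begin{document}
\title{Slopes of cuspidal automorphic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a global field of characteristic $p$. We prove that the generic Newton weight of a cuspidal automorphic representation of $G$, which records the $p$-adic valuations of almost all its Hecke eigenvalues, is at most $1$ on each simple coroot. Drinfeld and Kedlaya proved this for $GL(n)$, and for other groups they deduced it from a form of Arthur's conjecture. We make no assumption on $G$, on $p$, or on the ramification; in particular, $G$ need not be quasi-split.

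From a gap greater than $1$ and the determinant line bundle on a stack of shtukas, we construct a cohomology class on a curve whose residues do not add up to zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\bar X$ be a smooth projective geometrically connected curve over a finite field $\BF_q$ of characteristic $p$. Let $F$ be its function field, $\BA$ the ring of adeles of $F$, and $k$ an algebraic closure of $\BF_q$. Let $G$ be a connected reductive group over $F$.

\subsection{The main theorem}

\subsubsection{Newton weights}
Let $v$ be the valuation of $\Qbar_p$, and let $\pi$ be an irreducible cuspidal automorphic representation of $G(\BA)$ over $\Qbar_p$. Choose a non-empty affine open $X\subset\bar X$ over which $G$ is a reductive group scheme and $\pi$ is unramified. Set $\Pi:=\pi_1(X)$.

Let $u\in|X|$ be a closed point with residue field of order $q_u$. Applying $v/v(q_u)$ to the Satake parameter of $\pi_u$ gives a dominant rational weight $a^u(\pi)$ of $G$, well defined up to the action of $\Pi$; see \cite[\S10.4]{DK}. By \cite[Thm.~10.7.1(i)--(ii)]{DK}, there is a $\Pi$-invariant dominant rational weight $a^\eta(\pi)$ such that $a^u(\pi)\le a^\eta(\pi)$ for all $u$, with equality for all but finitely many $u$. This is the \emph{generic Newton weight} of $\pi$.

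\begin{theorem}\label{t:main}
For every cuspidal $\pi$ and every simple coroot $\check\alpha$ of $G$ one has
\[
(a^\eta(\pi),\check\alpha)\le 1 .
\]
\end{theorem}

In the terminology of \cite{DK}, $a^\eta(\pi)$ has \emph{small gaps}. This is the conclusion of \cite[Thm.~10.7.1(iii)]{DK}, with its conjectural hypothesis removed. The bound is sharp: the trivial representation of an anisotropic group is cuspidal, and its Newton weight is the half-sum $\rho$ of the positive roots.

\begin{cor}\label{c:rho}
Let $a_0$ be the projection of $a^\eta(\pi)$ to the invariants of the Weyl group. Then $a^u(\pi)\le a_0+\rho$ for all $u\in|X|$.
\end{cor}

\begin{proof}
The weight $a_0+\rho-a^\eta(\pi)$ is dominant and lies in the span of the roots, so it is a non-negative combination of simple roots.
\end{proof}

The same inequality holds at the ramified places, see Remark~\ref{r:ramified}. The next corollary is an automorphic counterpart of the decomposition of an $F$-isocrystal along a large gap.

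\begin{cor}\label{c:Eisenstein}
Let $\pi$ be an irreducible subquotient of the representation obtained by normalized induction from a cuspidal representation $\tau$ of a Levi factor $L$ of a parabolic $F$-subgroup. Its generic Newton weight $a^\eta(\pi)$ is the dominant conjugate of $a^\eta(\tau)$. Let $\Sigma$ be the set of simple coroots on which $a^\eta(\pi)$ exceeds $1$. Then $G$ has a parabolic subgroup defined over $F$, of the type obtained by deleting $\Sigma$ from the Dynkin diagram, with a Levi factor containing $L$.
\end{cor}

\begin{proof}
Let $g$ be the shortest element of the Weyl group taking $a^\eta(\tau)$ to $a^\eta(\pi)$. It is $\Pi$-invariant, and it takes the simple coroots of $L$ to positive coroots. By Theorem~\ref{t:main} for $L$, these positive coroots involve no element of $\Sigma$. Choose a $\Pi$-invariant dominant coweight $\chi$ that is non-zero on a simple root $\alpha$ exactly when $\check\alpha\in\Sigma$. Then $g^{-1}\chi$ is a central cocharacter of $L$ defined over $F$. It determines the required parabolic.
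\end{proof}

\subsection{Reformulation in terms of Langlands parameters}\label{ss:parameters}
Fix a prime $\ell\ne p$, embeddings of $\Qbar$ into $\Ql$ and $\Qbar_p$, and a square root of $p$. Let $\check G$ be the dual group over $\Ql$, with maximal torus $\check T$. Let $\LG$ be its semidirect product with the Galois group of the splitting field of the based root datum.

Given a level $N$ with support $\bar X\setminus X$ and a cocompact lattice $\Xi$ in the adelic center modulo its rational points, V.~Lafforgue \cite[Thm.~12.3]{VLa2} decomposes the space of $\Ql$-valued cusp forms of level $N$ invariant under $\Xi$ as a finite sum $\bigoplus_\sigma\fh_\sigma$. Here $\sigma:\Pi\to\LG$ runs through $\check G$-conjugacy classes of semisimple Langlands parameters, and one takes cusp forms on all the inner forms $G_\alpha$, $\alpha\in\ker^1(F,G)$, together. We call $\sigma$ \emph{cuspidal} if $\fh_\sigma\neq0$ for some $N$ and $\Xi$.

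The Frobenius eigenvalues of a cuspidal $\sigma$ are algebraic. So $\sigma$ has a generic Newton coweight $a^\eta(\sigma)$, which is a $\Pi$-invariant dominant rational coweight of $\check G$ \cite[Prop.~8.5.1]{DK}.

\begin{theorem}\label{t:parameters}
If $\sigma$ is cuspidal then $a^\eta(\sigma)$ is at most $1$ on each simple root of $\check G$.
\end{theorem}

This implies Theorem~\ref{t:main}. Indeed, twisting $\pi$ by a character does not change the numbers $(a^\eta(\pi),\check\alpha)$. After a twist, $\pi$ is trivial on some $\Xi$ and defined over $\Qbar$. It then occurs in some $\fh_\sigma$, and $a^\eta(\pi)=a^\eta(\sigma)$.

\subsection{Earlier work}
For split $G$, Corollary~\ref{c:rho} is due to V.~Lafforgue \cite[Prop.~2.1]{VLa}. For $GL(n)$, Theorem~\ref{t:main} is \cite[Thm.~6.2.1]{DK}; the proof there uses the irreducibility of cuspidal parameters. For general $G$, the substitute for irreducibility is \cite[Conj.~12.7]{VLa2}, which says that cuspidal parameters come from \emph{elliptic} Arthur parameters. It is shown in \cite{DK} that this conjecture implies Theorem~\ref{t:main}.

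Elliptic Arthur parameters for everywhere unramified cusp forms are constructed in \cite{AR}, so in the setting of that paper Theorem~\ref{t:main} follows from \cite{DK}. For split semisimple groups and arbitrary level, Arthur parameters are constructed in \cite{O1,O2}. These preprints do not assert ellipticity, which is the property needed in \cite{DK}. We use none of \cite{AR,O1,O2}.

We do not prove Conjecture~12.7 of \cite{VLa2}. We also do not answer Question~6.2.3 of \cite{DK}, which asks for a proof without $F$-isocrystals: our first step relies on the theorem of Drinfeld and Kedlaya.

\subsection{The method}
If $a^\eta(\sigma)$ has a gap greater than $1$, then \cite{DK} shows that a suitable representation $V\circ\sigma$ has a rank one summand whose slope is far from all the other slopes. From this summand and a cusp form we get a constant section $a$ of the cohomology of shtukas with two legs. We lift $a$ to the $\BG_m$-torsor of the determinant line bundle at the first leg. The failure of this lift to be an eigenvector of a Hecke operator at $u$, on the level of complexes, is a class $\kappa$ in $H^1$ of the curve $X\setminus u$. Using local shtukas, we show that $\kappa$ has no residue at the ramified places. A computation on the affine Grassmannian shows that its total residue at $u$ is not zero.

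Several ideas are borrowed. The relation between the Chern class of the determinant bundle and the Lie algebra of $\check G$ goes back to Ginzburg \cite{Gi}. Chern classes on shtukas, and commutation relations supported where two legs meet, appear in the study of periods and $L$-functions in \cite{BZSV,FYZ,LW,Wa}. The principle that excursions performed near a ramified place are of local nature comes from \cite{GL} and \cite{LH}.

\subsection{Organization of the article}
In \S\ref{s:slopes} we prove some lemmas on slopes and construct $V$. In \S\ref{s:shtukas} we state the facts about global shtukas that we need. In \S\ref{s:proof} we define $\kappa$ and reduce Theorem~\ref{t:parameters} to two statements about its residues. These are proved in \S\ref{s:ramified} and \S\ref{s:auxiliary}.

\section{Lemmas on slopes}\label{s:slopes}

Let $W\subset\Pi$ be the Weil group of $X$ and $\Pi^0:=\pi_1(X_k)$. We use geometric Frobenius elements. If $\gamma\in W$ has degree $d>0$ and $z\in\Qbar$ is an eigenvalue of $\gamma$, the \emph{slope} of $z$ is $v(z)/v(q^d)$. Thus $\Ql(-1)$ has slope $1$. For a place $w$, we write $I_w\subset W_w$ for the local inertia and Weil groups.

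We use the following results about a lisse sheaf $E$ on $X$ with algebraic Frobenius eigenvalues \cite[Thm.~1.3.3 and Prop.~5.2.2]{DK}.
\begin{enumerate}
\item[(S1)] The slopes of $E$ at any closed point lie between the smallest and the largest generic slope. If $E$ is indecomposable, consecutive generic slopes differ by at most $1$.
\item[(S2)] (Deligne.) If the slopes of $E$ lie in $[r_0,r_1]$, then those of $H^0(X_k,E)$ lie in $[r_0,r_1]$, and those of $H^1(X_k,E)$ and $H^1_c(X_k,E)$ lie in $[r_0,r_1+1]$.
\end{enumerate}

\subsection{Slopes at the boundary}

\begin{lem}\label{l:boundary}
Suppose that the slopes of $E$ at all closed points of $X$ lie in $[r_0,r_1]$. Let $w$ be any place of $F$ and let $\gamma\in W_w$ have positive degree. Then the eigenvalues of $\gamma$ on $E$ are algebraic, with slopes in $[r_0,r_1]$.
\end{lem}

\begin{proof}
After passing to a finite \'etale cover and a power of $\gamma$, we can assume that $I_w$ acts unipotently. The sum of the spaces of inertia invariants at the boundary points sits in an exact sequence between $H^0(X_k,E)$ and $H^1_c(X_k,E)$. So the slopes of $E^{I_w}$ are at least $r_0$. Filter $E$ by the kernels of the powers of the monodromy operator. The graded pieces embed into $E^{I_w}(-i)$ with $i\ge0$, which gives the lower bound. For the upper bound, apply this to $E^*$.
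\end{proof}

\begin{rem}\label{r:ramified}
Apply the lemma to the irreducible representations of $\check G$, on a cover of $X$ over which $\sigma$ takes values in $\check G$. One finds that the Newton coweight of $\sigma(\gamma)$ is at most $a^\eta(\sigma)$ for every $w$ and every $\gamma\in W_w$ of positive degree. So for cuspidal $\sigma$, Theorem~\ref{t:parameters} bounds it by $a_0+\rho$.
\end{rem}

\subsection{Isolated lines}

\subsubsection{Definition}\label{sss:isolated}
Let $\cV$ be a lisse sheaf on $X$ with algebraic Frobenius eigenvalues. An \emph{isolated line} in $\cV$ is a decomposition $\cV=\theta\oplus\cV'$ with the following properties. The sheaf $\theta$ has rank one and is trivial on $\Pi^0$; let $r$ be its slope. The slopes of $\cV'$ at all closed points lie in a half-line $J$ of the form $(-\infty,r-1-\varepsilon]$ or $[r+1+\varepsilon,\infty)$, where $\varepsilon>0$.

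Note that $\theta^{-1}$ is then an isolated line in $\cV^*$.

\begin{lem}\label{l:split}
In this situation, let $E$ be a continuous finite-dimensional representation of $W$ such that for each $u\in|X|$, every eigenvalue of $\Fr_u$ on $E$ is an eigenvalue of $\Fr_u$ on $\cV$. Then there is a unique decomposition $E=E^\flat\oplus E^\sharp$ such that

(i) $\Pi^0$ acts trivially on $E^\flat$, and $W$ acts unipotently on $E^\flat\otimes\theta^{-1}$;

(ii) all the slopes of $E^\sharp$ lie in $J$.
\end{lem}

\begin{proof}
Uniqueness is clear. The Frobenius eigenvalues of $E$ are $\ell$-adic units, so $E$ is a lisse sheaf. We can assume that it is indecomposable. Its generic slopes lie in $\{r\}\cup J$. By (S1), either its slopes at all closed points lie in $J$, or they all equal $r$.

In the second case the only eigenvalue of $\Fr_u$ is $\theta(\Fr_u)$. So $E\otimes\theta^{-1}$ is unipotent by Chebotarev's theorem. Since $1$ is not an eigenvalue of Frobenius on $H^1(X_k,\Ql)$, induction on the rank shows that $\Pi^0$ acts trivially.
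\end{proof}

\subsection{The representation attached to a large gap}

\subsubsection{Notation}\label{sss:V}
Let $\chi\ne0$ be a $\Pi$-invariant dominant coweight of $G$ in the coroot lattice. Let $V_\chi$ be the representation of $\LG$ that corresponds under geometric Satake to the intersection complex of the Schubert variety of $\chi$, normalized to have weight $0$. Its restriction to $\check G$ is irreducible of highest weight $\chi$. For a representation $U$, we denote by $U(\mu)$ the weight space of weight $\mu$. Set
\[
h_\chi:=\sum_\alpha(\alpha,\chi)\,\alpha ,
\]
where $\alpha$ runs through the roots of $G$. We view $h_\chi$ as an element of the Lie algebra of $\check T$. It acts on $U(\mu)$ by the integer $\sum_\alpha(\alpha,\chi)(\alpha,\mu)$.

\begin{prop}\label{p:line}
Let $\sigma$ be a parameter with algebraic Frobenius eigenvalues such that $a^\eta(\sigma)$ does not have small gaps. Then, after conjugating $\sigma$ by an element of $\check G$, one can choose $\chi$ so that

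(i) $V_\chi(\chi)$ and the sum of the other weight spaces are $\sigma$-stable, and they define an isolated line in $V_\chi\circ\sigma$ with $J=(-\infty,r-1-\varepsilon]$;

(ii) $\sigma(\Pi)$ centralizes $h_\chi$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of simple roots of $\check G$ on which $\nu:=a^\eta(\sigma)$ exceeds $1$. It is non-empty and $\Pi$-stable. Choose $\chi$ as in \S\ref{sss:V}, non-zero on a simple coroot of $\check G$ exactly when the corresponding root is in $\Sigma$. Every weight of $V_\chi$ other than $\chi$ is at most $\chi-\beta$ for some $\beta\in\Sigma$. So the top generic slope $r$ of $V_\chi\circ\sigma$ has multiplicity one, and the others are at most $r-1-\varepsilon$ for some $\varepsilon>0$. By (S1), $V_\chi\circ\sigma=\theta\oplus\cV'$, where $\theta$ has rank one and slope $r$, and the slopes of $\cV'$ at all closed points lie in $J$.

Choose a closed point with Newton coweight $\nu$. Conjugate $\sigma$ so that the slope homomorphism at this point \cite[\S8.3]{DK} is the rational cocharacter $\nu$ of $\check T$. Then $\theta=V_\chi(\chi)$, and $\cV'$ is the sum of the other weight spaces. The stabilizer of this pair of subspaces in $\LG$ is generated by the Galois group and the standard Levi subgroup $\check M$ obtained by deleting $\Sigma$. The element $h_\chi$ is invariant under the Galois group and the Weyl group of $\check M$. This proves (ii).

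By class field theory, $\theta^m$ is trivial on $\Pi^0$ for some $m>0$. Since $V_{m\chi}$ is the Cartan component of $V_\chi^{\otimes m}$, replacing $\chi$ by $m\chi$ gives (i).
\end{proof}

\section{Recollections on shtukas}\label{s:shtukas}

\subsection{Excursion operators}

\subsubsection{Systems}
Let $\Gamma$ be a group. By a \emph{$\Gamma$-system} we mean a family of linear functors $U\mapsto H_{I,U}$ from representations of $(\LG)^I$ to $\Ql[\Gamma^I]$-modules, indexed by finite sets $I$, together with fusion isomorphisms for maps of finite sets as in \cite[\S0]{VLa2}. By fusion, the underlying vector space depends only on the restriction of $U$ to the diagonal, and we denote it by $H_U$. Coevaluation and evaluation give maps
\[
\cre:H_{\mathbf 1}\to H_{U\boxtimes U^*},\qquad \ann:H_{U\boxtimes U^*}\to H_{\mathbf 1}.
\]

The following formal lemma is due to Drinfeld; see \cite{LZ}.

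\begin{lem}\label{l:formal}
Let $H$ be a $\Gamma$-system and $\gamma\in\Gamma^n$. To each regular map $\Phi:(\LG)^n\to\Hom(U,U')$ that is equivariant for conjugation, one can attach an operator $S_\Phi(\gamma):H_U\to H_{U'}$ with the following properties. It is linear in $\Phi$, compatible with composition and with adding unused variables, and natural in $H$. If $\Phi$ is constant, it is given by functoriality. If $U=U'$ is a representation of $(\LG)^n$ and $\Phi$ is the action map, it is the action of $\gamma$.
\end{lem}

To define $S_\Phi(\gamma)$, write $\Phi(g)=\varphi\circ(\mathrm{id}_U\otimes(g,1)\xi)$, where $\xi$ is a diagonally invariant vector in a representation $U''$ of $(\LG)^{n+1}$ and $\varphi:U\otimes U''\to U'$ is equivariant. Then compose the maps given by $\xi$, $(\gamma,1)$, and $\varphi$. Connectedness of the group plays no role. For scalar $\Phi$ one gets excursion operators.

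\subsection{Global shtukas}\label{ss:global}
Fix $N$ and $\Xi$. The stack of shtukas of level $N$ modulo $\Xi$, with legs in $X^I$, carries Satake sheaves $\cS_U$. Their direct images with compact supports on $X^I$ are inductive systems of constructible complexes, and all cohomology groups below are the corresponding inductive limits. These direct images do not change if the modifications at the legs are performed one after another. For arbitrary $G$ one has the following facts.

\begin{enumerate}
\item[(G1)] The cohomology sheaves are ind-lisse. Their geometric generic stalks $H^j_{I,U}$ carry an action of the group $\widetilde W_I$ generated by the geometric Galois group of the generic point of $X^I$ and the partial Frobenius morphisms. This action factors through $W^I$, and for each $j$ one gets a $W$-system \cite[\S\S4--6]{X2}.

\item[(G2)] $H^0_{\mathbf 1}$ is the space of compactly supported automorphic functions on the groups $G_\alpha$. For scalar $\Phi$, the operators $S_\Phi(\gamma)$ commute and preserve $\fh_\sigma$, on which their only eigenvalue is $\Phi(\sigma(\gamma))$ \cite[Thm.~12.3]{VLa2}.

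\item[(G3)] Let $u\in|X|$. Over $(X\setminus u)^I$, the Hecke operator $T_{U,u}$ is the following composition: create two legs at a geometric point of $u$, labelled $U$ and $U^*$; apply the partial Frobenius of the first of them $\deg u$ times; annihilate them \cite[Prop.~6.2 and \S12.3]{VLa2}. It acts on $\fh_\sigma$ by the scalar $\Tr(\sigma(\Fr_u),U)$.

\item[(G4)] Let $V=V_\chi$. The sheaf $\cS_{V\boxtimes V^*}$ is self-dual relative to $X^2$. This gives a $W^2$-invariant pairing $\langle\ ,\ \rangle$ on $H^0_{V\boxtimes V^*}$, under which $T_{U,u}$ is adjoint to $T_{U^*,u}$. Up to a non-zero constant, $\cre$ is adjoint to $\ann$ for this pairing and the usual pairing of functions \cite[\S\S5, 9, 12]{VLa2}.
\end{enumerate}

The equality in (G3) is an equality of cohomological correspondences that is local at $u$; see \cite[\S6]{VLa2} and \cite[\S6]{XZ}. The legs indexed by $I$ are only parameters in it. So it remains true if their Satake sheaf is replaced by any complex pulled back from their local Hecke stack.

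\section{Proof of Theorem~\ref{t:parameters}}\label{s:proof}

From now on $V=V_\chi$ is as in \S\ref{sss:V}.

\subsection{The determinant torsor}
A modification $\mathcal E\dashrightarrow\mathcal E'$ of $G$-bundles at a point $x$ of $X$ determines a line, namely the relative determinant of the lattices $\ad\mathcal E$ and $\ad\mathcal E'$ at $x$. This defines a line bundle $\cL$ on the local Hecke stack. Let $\varpi$ be the projection from the corresponding $\BG_m$-torsor, and set $\cS_V^\times:=R\varpi_*\varpi^*\cS_V$. There is a distinguished triangle
\begin{equation}\label{e:triangle}
\cS_V\to\cS_V^\times\to\cS_V(-1)[-1].
\end{equation}

Consider the stack of shtukas $\mathcal E_0\dashrightarrow\mathcal E_1\dashrightarrow{}^\tau\mathcal E_0$ with first modification at $x$ and second modification at $y$. Put $\cS_V$ or $\cS_V^\times$ on the first modification and $\cS_{V^*}$ on the second. Let $K$ and $K^\times$ be the resulting direct images with compact supports on $X\times X$. Let $H^j$ and $\hat H^j$ be the geometric generic stalks of their cohomology sheaves. By \eqref{e:triangle} we have an exact sequence
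\begin{equation}\label{e:Gysin}
H^{j-2}(-1)\xrightarrow{\,c\,}H^j\to\hat H^j\to H^{j-1}(-1)\xrightarrow{\,c\,}H^{j+1},
\end{equation}
where $c$ is the Chern class of $\cL$. The same sequence exists for sheaves, so by (G1) the sheaves $\cH^j(K^\times)$ are ind-lisse on all of $X\times X$.

The operators $T_{U,u}$ act on $K^\times$ over $(X\setminus u)^2$. Away from the Frobenius translates of the diagonal, the order of the two modifications is irrelevant. There the partial Frobenius of $x$ pulls $\cL$ back to $\cL^{\otimes q}$, and that of $y$ pulls it back to $\cL$. So both act on the torsor, and $\widetilde W:=\widetilde W_{\{1,2\}}$ acts on $\hat H^j$, commuting with the Hecke operators. The sequence \eqref{e:Gysin} is equivariant, \emph{with the Tate twist attached to the first variable}.

Unless we say otherwise, $W$ and its subgroups act through the first factor of $W^2$.

\subsection{Eigenvectors}\label{ss:eigen}
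Let $\sigma$ be a cuspidal parameter such that $V\circ\sigma$ has an isolated line $\theta$. We use the notation $r$, $J$ of \S\ref{sss:isolated}. For a Hecke module $M$, let $M[\sigma]$ be the subspace on which every $T_{U,u}$ acts by $\Tr(\sigma(\Fr_u),U)$. Set
\[
Q_u(z):=\sum_i(-1)^iT_{\Lambda^iV,u}\,z^{\dim V-i}.
\]
By Lemma~\ref{l:formal}, (G3), and the Cayley--Hamilton theorem, $Q_u(\Fr_u)=0$ on $H^j$. There is a similar relation for the second leg.

\begin{lem}\label{l:finite}
Let $M$ be $\hat H^j$, or a subquotient of $H^j$ as a module over $W^2$ and the Hecke operators.

(i) $M[\sigma]$ is a union of finite-dimensional representations of $W^2$.

(ii) In the second case these representations satisfy the hypothesis of Lemma~\ref{l:split}, with $\cV=V\circ\sigma$ for the first factor and $\cV=V^*\circ\sigma$ for the second.
\end{lem}

\begin{proof}
Statement (ii) follows from the relations above. These relations and \eqref{e:Gysin} also show that lifts of $(\Fr_u,1)$ and $(1,\Fr_u)$ to $\widetilde W$ are annihilated on $M[\sigma]$ by non-zero polynomials. The kernel of the degree map $\widetilde W\to\BZ^2$ acts locally finitely. Hence $\widetilde W$ acts locally finitely. By Drinfeld's lemma \cite[\S3]{X1} and ind-lisseness, it acts through $W^2$.
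\end{proof}

\subsubsection{The class $a$}\label{sss:a}
Let $f\in\fh_\sigma$. Apply Lemma~\ref{l:split}, for both factors, to the representation of $W^2$ generated by $\cre(f)\in H^0[\sigma]$. Let $E$ be the summand that is of type $\flat$ for both factors, and let
\[
a=a(f)\in E
\]
be the component of $\cre(f)$. It is invariant under $\Pi^0\times\Pi^0$. Let $\gamma$ be an element of positive degree in any local Weil group. By Lemma~\ref{l:boundary}, $a$ is also the component of $\cre(f)$ in the joint generalized eigenspace of $(\gamma,1)$ and $(1,\gamma)$ with eigenvalues $\theta(\gamma)$ and $\theta(\gamma)^{-1}$.

\begin{lem}\label{l:extension}
Let $\hat E\subset\hat H^1[\sigma]$ be the preimage of $E(-1)$, and let $B:=(H^1/cH^{-1}(-1))[\sigma]$. Then the sequence
\begin{equation}\label{e:extension}
0\to B\to\hat E\to E(-1)\to0
\end{equation}
is exact.
\end{lem}

\begin{proof}
We have to prove surjectivity. The slope of $E(-1)$ is $r+1$, which does not belong to $\{r\}\cup J$. So $c(E(-1))=0$ by Lemma~\ref{l:finite}(ii), and $Q_u(\Fr_u)$ is invertible on $E(-1)$.

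Lift $(\Fr_u,1)$ to $\tilde\gamma\in\widetilde W$. The operator $Q_u(\tilde\gamma)$ on $\hat H^1$ kills the image of $H^1$. It therefore induces a Hecke-equivariant map $E(-1)\to\hat H^1$. The image of this map lies in $\hat E$, and its composition with the projection to $E(-1)$ is $Q_u(\Fr_u)$.
\end{proof}

\subsection{The class $\kappa$}
Let $\bar F\supset k$ be an algebraic closure of $F$. From now on the second leg $y$ is the tautological $\bar F$-point of $X$, so $K^\times$ becomes a complex on $X_{\bar F}$. Sections of $\cH^1(K^\times)$ over $X_{\bar F}$ that lie in $\hat H^1[\sigma]$ are the same as $\Pi^0$-invariant vectors of $\hat H^1[\sigma]$.

\subsubsection{Definition}\label{sss:kappa}
For $u\in|X|$ set
\[
t_u:=T_{V^*,u}-\Tr(\sigma(\Fr_u),V^*).
\]
An \emph{admissible pair} $(u,\lambda)$ consists of $u\in|X|$ and a morphism of sheaves $\lambda:\cH^0(K^\times)\to\Ql$ on $X_{\bar F}$ such that $\lambda\circ t_u=0$.

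Let $S$ be an affine curve, or a closed rigid analytic annulus, over an algebraically closed extension of $\bar F$, with a map to $(X\setminus u)_{\bar F}$. Since $S$ has $\ell$-cohomological dimension $1$, there is an exact sequence
\[
0\to H^1(S,\cH^0(K^\times))\to H^1(S,\tau_{\ge0}K^\times)\to H^0(S,\cH^1(K^\times))\to0 .
\]
Let $s$ be a section of $\cH^1(K^\times)$ over $S$ with $t_us=0$. Choose a lift $\tilde s$ to the middle term. Then $t_u\tilde s$ lies in the first term, and we set
\[
\kappa_{u,\lambda}(s):=\lambda(t_u\tilde s)\in H^1(S,\Ql).
\]
This class does not depend on $\tilde s$, because $\lambda\circ t_u=0$. It is linear in $s$ and compatible with pullback. It vanishes if $s$ has a lift killed by $t_u$.

\begin{prop}\label{p:ramified}
In the situation of \S\ref{sss:a}, the class $a$ has a $\Pi^0$-invariant lift $\hat a\in\hat E$ with the following property. For every admissible pair $(u,\lambda)$, the class
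\[
\kappa_{u,\lambda}(\hat a)\in H^1((X\setminus u)_{\bar F},\Ql)
\]
has residue zero at every geometric point of $\bar X\setminus X$.
\end{prop}

\begin{prop}\label{p:auxiliary}
There is an $\LG$-equivariant endomorphism $\Omega$ of $V\otimes V^*$ with the following properties.

(i) The composition $V(\chi)\otimes V^*\to V\otimes V^*\xrightarrow{\Omega}V\otimes V^*\to V(\chi)\otimes V^*$ equals $\pm\,\mathrm{id}\otimes h_\chi$.

(ii) Let $\hat a$ and $(u,\lambda)$ be as in Proposition~\ref{p:ramified}. The residue of $\kappa_{u,\lambda}(\hat a)$ at a geometric point of $u$ is the value of $\lambda$ on the image in $\hat H^0$ of
\[
\Psi(a):=(\ann\circ\gamma''\circ\Omega\circ\gamma'\circ\cre)(a)\in H^0 .
\]
Here $\cre$ creates two new legs $z,z'$ labelled $V^*,V$, the operator $\Omega$ acts on the legs $x,z$, and $\ann$ annihilates $z,z'$. The elements $\gamma',\gamma''\in W$ depend on the geometric point and act on the leg $z$, and $\gamma''\gamma'$ is a Frobenius element at $u$.
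\end{prop}

These propositions are proved in \S\ref{s:ramified} and \S\ref{s:auxiliary}.

\subsection{Reduction of Theorem~\ref{t:parameters} to Propositions~\ref{p:ramified} and~\ref{p:auxiliary}}
Suppose that $\sigma$ is cuspidal and $a^\eta(\sigma)$ does not have small gaps. Conjugate $\sigma$ and choose $\chi$ as in Proposition~\ref{p:line}.

\subsubsection{The choice of $\lambda$}
Let $f\in\fh_\sigma$ be a non-zero common eigenvector of the excursion operators. The pairing of functions is non-degenerate on cusp forms, so $\langle f',f\rangle\ne0$ for some $\sigma'$ and some $f'\in\fh_{\sigma'}$. By adjointness of Hecke operators,
\[
\Tr(\sigma'(\Fr_u),U^*)=\Tr(\sigma(\Fr_u),U)
\]
for all $u$ and $U$. Hence $V\circ\sigma'\simeq(V\circ\sigma)^*$, and this sheaf has the isolated line $\theta^{-1}$. Proposition~\ref{p:ramified} gives lifts $\hat a$ of $a=a(f)$ and $\hat a'$ of $a'=a(f')$.

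Combining (G4) with the multiplication on $R\varpi_*\Ql$ and the map $R\varpi_*\Ql\to\Ql(-1)[-1]$, we get a pairing
\[
\cH^1(K^\times)\otimes\cH^0(K^\times)\to\Ql(-1),
\]
under which $T_{U,u}$ is adjoint to $T_{U^*,u}$. Trivialize the Tate twist over $\bar F$ and let $\lambda$ be the pairing with $\hat a'$. Then $(u,\lambda)$ is admissible for every $u$. The composition of $\lambda$ with $H^0\to\hat H^0$ is $\pm\langle a',\,\cdot\,\rangle$.

\subsubsection{The residues at $u$}
Fix a Frobenius element $\gamma_0$. Choose a polynomial $P$ that equals $1$ to high order at $\theta(\gamma_0)$ and vanishes to high order at the other eigenvalues of $\sigma(\gamma_0)$ on $V$. Set
\[
e:=P(\gamma_0)\otimes P(\gamma_0^{-1})\in\Ql[W^2].
\]
Then $a=e\cre(f)$, and $a'$ is obtained from $\cre(f')$ by applying the adjoint of $e$. By (G4) and Proposition~\ref{p:auxiliary}(ii), the residue of $\kappa_{u,\lambda}(\hat a)$ at a geometric point of $u$ is a fixed non-zero constant times
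\[
\langle f',\ (\ann\circ\, e\circ\Psi\circ e\circ\cre)(f)\rangle .
\]

By Lemma~\ref{l:formal}, the operator applied to $f$ is an excursion operator. By (G2), its eigenvalue on $f$ is found by evaluating the same composition on the representations themselves, with $W$ acting through $\sigma$. Under $\sigma$, the element $e$ becomes the projector onto $V(\chi)\otimes V(\chi)^*$. By Proposition~\ref{p:auxiliary}(i), the eigenvalue is $\pm\Tr(\sigma(\gamma'')h_\chi\sigma(\gamma'),V^*)$. Since $\sigma(\Pi)$ centralizes $h_\chi$, this trace equals
\begin{equation}\label{e:trace}
\Tr(\sigma(\Fr_u)h_\chi,V^*).
\end{equation}
In particular, the residue is the same at all geometric points of $u$.

\subsubsection{End of the proof}
The residues of a class in $H^1((X\setminus u)_{\bar F},\Ql)$ add up to zero. By Proposition~\ref{p:ramified}, the number \eqref{e:trace} therefore vanishes for every $u$.

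Set $b:=\sum_\alpha(\alpha,\chi)^2>0$. The line $V(\chi)^*$ contributes $-b\,\theta(\Fr_u)^{-1}$ to \eqref{e:trace}, and this has valuation $v(b)-r\,v(q_u)$. The operator $h_\chi$ has integer eigenvalues and commutes with $\sigma(\Fr_u)$. So the rest of the trace is an integral combination of Frobenius eigenvalues of valuation at least $(1+\varepsilon-r)\,v(q_u)$. Thus \eqref{e:trace} is non-zero as soon as $v(q_u)\ge v(b)$. This is a contradiction. \qed

\section{Proof of Proposition~\ref{p:ramified}}\label{s:ramified}

We keep the notation of \S\ref{ss:eigen}. Let $w$ be a $k$-point of $\bar X\setminus X$; we use the same letter for the corresponding place. Let $K_w\subset G(F_w)$ and $K^w\subset G(\BA^w)$ be the level subgroups. Let $\mathbf C$ be a completed algebraic closure of the completion $\breve F_w$ of $Fk$ at $w$, and embed $\bar F$ into $\mathbf C$ over $Fk$.

For an open subgroup $I\subset I_w$ that is normal in $W_w$, let $F'$ be the corresponding extension of $\breve F_w$. Then
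\[
\cD:=\Spd F'\times_k\Spd\mathbf C
\]
is a punctured open disc over $\mathbf C$. It is a finite cover of the punctured residue disc of $w$ in the curve $X\times\{y\}$. We call a closed annulus $\cA\subset\cD$ centered at the puncture \emph{good} if on $\cA$ the point $x$ is nowhere equal to a Frobenius translate of $y$. Good annuli exist, because the absolute values of these translates form a discrete set.

\subsection{Local shtukas}

\subsubsection{Hecke functors}\label{sss:FS}
We use the category of lisse sheaves on the stack of $G_{F_w}$-bundles on the Fargues--Fontaine curve and its Hecke functors $\mathsf T_U$ \cite[Ch.~IX]{FS}. Let $A$ be the compact object obtained by extending $\mathrm{c\text{-}Ind}_{K_w}^{G(F_w)}\Ql$ by zero from the open stratum of trivial bundles. For each $j$, the spaces
\[
M^j_U:=\Hom(A,\mathsf T_UA[j])
\]
form a $W_w$-system. The space $M^0_{\mathbf 1}$ is the Hecke algebra of $K_w$. Since the compactly induced representation is projective,
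\begin{equation}\label{e:projective}
M^j_{\mathbf 1}=0\quad\text{for }j\ne0 .
\end{equation}
The object $\mathsf T_UA$ is compact, so inertia acts on it through a finite-dimensional algebra \cite[\S\S IX.1--IX.2]{FS}. Frobenius normalizes this algebra. By Grothendieck's argument, inertia acts quasi-unipotently.

Let $\mathsf T_V^\times$ be the Hecke functor with kernel $\cS_V^\times$. Set
\[
\cM:=R\Hom(A,\mathsf T_V\mathsf T_{V^*}A),\qquad
\cM^\times:=R\Hom(A,\mathsf T^\times_V\mathsf T_{V^*}A),\qquad M^j:=H^j(\cM).
\]
From \eqref{e:triangle} we get a $W_w^2$-equivariant triangle $\cM\to\cM^\times\to\cM(-1)[-1]$, again with the twist in the first variable. The algebra $\End A$ acts on this triangle through the second argument. From now on we fix $I$ so small that it acts unipotently on $M^0$.

\subsubsection{Uniformization}\label{sss:uniformization}
The restriction of $\mathsf T_UA$ to the trivial stratum is the compactly supported cohomology of the space of local shtukas of level $K_w$ with trivial isocrystal \cite[\S IX.3]{FS}. Beauville--Laszlo gluing defines an \'etale morphism from this space to the analytified stack of global shtukas. This morphism is compatible with Satake sheaves, partial Frobenius morphisms, and fusion, so it induces a morphism of $W_w$-systems on cohomology. This is proved by Li-Huerta \cite[\S\S5--6]{LH}.

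Perform the gluing for each $G_\alpha$ and translate by $G(\BA^w)$. We obtain a morphism from the product of the local space and $G(\BA^w)/K^w$. It is invariant under $G_\alpha(F)\Xi$, and equivariant under $G(\BA^w)$ as $K^w$ varies. For a smooth representation $H$ of $G(F_w)$ one has
\[
\bigl(H\otimes C_c(G(\BA^w)/K^w)\bigr)_{G_\alpha(F)\Xi}
=H\otimes_{G(F_w)}C_c^\infty(G_\alpha(F)\Xi\backslash G(\BA)/K^w).
\]
Hence each $\varphi\in H^0_{\mathbf 1}$ defines a morphism of $W_w$-systems
\[
\Theta_\varphi:M^0_U\to H^0_U\quad\text{with}\quad\Theta_\varphi(1)=\varphi .
\]

Over a good annulus $\cA$, gluing identifies the local and the global modifications at $x$, and therefore their determinant torsors. So the same trace map, with the triangle \eqref{e:triangle} as coefficients, gives
\[
\Theta^\times_\varphi:H^1(I,\cM^\times)\to H^1(\cA,K^\times).
\]
This map is compatible with $\Theta_\varphi:M^0(-1)\to H^0(-1)$. It depends linearly on $\varphi$, and
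\begin{equation}\label{e:equivariance}
T_{U,u}\circ\Theta^\times_\varphi=\Theta^\times_{T_{U,u}\varphi}\quad\text{for all $U$ and all }u\in|X| .
\end{equation}

\subsection{Lifting on the local side}
Fix $\gamma\in W_w$ of degree $d>0$ and set $z_0:=\theta(\gamma)$. By Lemma~\ref{l:boundary},
\begin{equation}\label{e:nonresonance}
\text{$z_0$ is a simple eigenvalue of $\sigma(\gamma)$ on $V$, and $q^{\pm d}z_0$ are not eigenvalues.}
\end{equation}
Let $R$ be the algebra of class functions on $\LG$, and let $\fm\subset R$ be the maximal ideal of $\sigma(\gamma)$. The algebra $R$ acts on $A$, and on any $W_w$-system, by the excursion operators $S_\Phi(\gamma)$. Set $R':=R[\gamma_1,\gamma_2]$, where the variables $\gamma_1$ and $\gamma_2$ act as $(\gamma,1)$ and $(1,\gamma)$. Consider the maximal ideals
\[
\fn_i:=(\fm,\ \gamma_1-q^{id}z_0,\ \gamma_2-z_0^{-1})\subset R' .
\]
For an $R'$-module $M$, localizing $M(-1)$ at $\fn_i$ is the same as localizing $M$ at $\fn_{i-1}$.

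\begin{lem}\label{l:local}
(i) $M^j_{\fn_1}=M^j_{\fn_{-1}}=0$ for all $j$.

(ii) $M^j_{\fn_0}=0$ for $j\ne0$.

(iii) The map $H^1(I,\cM^\times)\to M^0(-1)$ becomes surjective after localization at $\fn_1$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:formal}, $\gamma_1$ is annihilated by the characteristic polynomial of $V$, viewed as a polynomial over $R$. So (i) follows from \eqref{e:nonresonance}.

Let $\hat R$ be the completion of $R$ at $\fm$. By \eqref{e:nonresonance} and Hensel's lemma, there are polynomials $P_1,P_2$ over $\hat R$ with the following property. Their values at the tautological element of $\LG$ over $\cO(\LG)\otimes_R\hat R$, acting on $V$ and $V^*$, are mutually transposed projectors of rank one, corresponding to the eigenvalues that lift $z_0$ and $z_0^{-1}$. For $P:=P_1\otimes P_2$ it follows that
\[
P=P\circ\cre\circ\ann\circ P .
\]
By Lemma~\ref{l:formal}, the same identity holds on $M^j\otimes_R\hat R$, with $P=P_1(\gamma_1)P_2(\gamma_2)$. For $j\neq 0$ its right-hand side vanishes by \eqref{e:projective}. Since $P$ is a unit at $\fn_0$, faithful flatness gives (ii).

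We have $H^i(I,M^j)=0$ for $i>1$, and $H^1(I,M^j)$ is a quotient of $M^j(-1)$. The map in (iii) is the composition
\[
H^1(I,\cM^\times)\to H^0(I,\cM)(-1)\to(M^0)^I(-1)\to M^0(-1).
\]
The second arrow is surjective. The cokernel of the third embeds into $M^0(-2)$ by the monodromy operator, so its localization at $\fn_1$ is zero by (i). The cokernel of the first embeds into $H^2(I,\cM)$, which is an extension of a submodule of $M^2$ by a quotient of $M^1(-1)$. Its localization at $\fn_1$ is zero by (i) and (ii).
\end{proof}

\begin{cor}\label{c:local}
Let $\cA$ be a good annulus. There is an $I$-invariant lift $s\in\hat E$ of $a$ such that $\kappa_{u,\lambda}(s)=0$ in $H^1(\cA,\Ql)$ for every admissible pair $(u,\lambda)$.
\end{cor}

\begin{proof}
Let $M'\subset M^0$ be the $R'$-submodule such that $M'(-1)$ is the image of $H^1(I,\cM^\times)$. By Lemma~\ref{l:local}(iii), $g\cdot\cre(1)\in M'$ for some $g\in R'\setminus\fn_0$. So $\Theta_f(M')$ contains $gR'\cre(f)$. The module $R'\cre(f)$ is finite-dimensional. By (G2) and \S\ref{sss:a}, $a$ is the component of $\cre(f)$ at $\fn_0$. Hence $a\in\Theta_f(M')$.

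Choose $\tilde m\in H^1(I,\cM^\times)$ whose image in $H^0(-1)$ is $a$, and set $\tilde s:=\Theta_f^\times(\tilde m)$. By \eqref{e:equivariance}, $\tilde s$ is an eigenvector of all the operators $T_{U,u}$, with the same eigenvalues as $f$. The section $s$ of $\cH^1(K^\times)$ over $\cA$ defined by $\tilde s$ therefore belongs to $\hat H^1[\sigma]$. By Lemma~\ref{l:finite}(i), the corresponding sheaf on $\cD$ is pulled back from $\Spd F'$. The preimage of $\cA$ in the cover of $\cD$ defined by any finite separable extension of $F'$ is connected, so $s$ is an $I$-invariant vector. It lifts $a$, and its own lift $\tilde s$ is killed by every $t_u$.
\end{proof}

\subsection{End of the proof}

\subsubsection{Construction of $\hat a$}
Let $\delta\in H^1(X_k,B)$ be the image of $a$ under the connecting map of \eqref{e:extension}. It is a generalized eigenvector of Frobenius, with the same eigenvalue as $\theta(-1)$; the slope of this eigenvalue is $r+1$.

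By Lemmas~\ref{l:finite} and~\ref{l:split}, $B=B^\flat\oplus B^\sharp$. By (S2), the slopes of $H^1(X_k,B^\sharp)$ lie in $J+[0,1]$, which does not contain $r+1$. So $\delta$ lies in the tensor product of $B^\flat$ and the weight $2$ part of $H^1(X_k,\Ql)$. By Corollary~\ref{c:local}, the restriction of $\delta$ to an open subgroup of the inertia group at each boundary point is zero. Therefore $\delta$ comes from $H^1(\bar X_k,\Ql)\otimes B^\flat$. Since $H^1(\bar X_k,\Ql)$ has weight $1$, we get $\delta=0$.

Thus $a$ lifts to $\hat E^{\Pi^0}$. We choose the lift $\hat a$ in the generalized Frobenius eigenspace with the eigenvalue of $\theta(-1)$.

\subsubsection{The residue at $w$}
Let $s$ be any $I$-invariant vector of $\hat H^1[\sigma]$. The complex $K^\times$, the operator $t_u$, the morphism $\lambda$, and the section $s$ are all defined on the whole of $\cD$. So $\kappa_{u,\lambda}(s)$ is defined on every closed annulus in $\cD$ centered at the puncture, good or not, compatibly with restriction. The restriction maps on $H^1(-,\Ql)=\Ql(-1)$ between such annuli are isomorphisms. Hence the vanishing of $\kappa_{u,\lambda}(s)$ does not depend on the annulus. Let $Z$ be the space of those $s$ for which it vanishes for all admissible pairs.

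We claim that $\gamma Z\subset Z$. Indeed, $\gamma$ defines an automorphism of $\cD$ lying over the $d$-th power of the partial Frobenius of $x$. It takes good annuli to good annuli, and over them it acts on $K^\times$, commuting with $t_u$. So $\kappa_{u,\lambda}(\gamma s)$ is the pullback of $\kappa_{u,\lambda\circ\gamma}(s)$. The pair $(u,\lambda\circ\gamma)$ is again admissible, which proves the claim.

The vector $s$ from Corollary~\ref{c:local} belongs to $Z$, and $s-\hat a\in B$. By Lemma~\ref{l:boundary}, the slopes of $\gamma$ on $B$ lie in $\{r\}\cup J$. On the other hand, $\hat a$ is a generalized eigenvector of $\gamma$ of slope $r+1$. So $\hat a$ is obtained from $s$ by applying a polynomial in $\gamma$, and $\hat a\in Z$.

The restriction of the global class $\kappa_{u,\lambda}(\hat a)$ to an annulus in $\cD$ is a non-zero multiple of its residue at $w$. Therefore this residue is zero. \qed

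\section{Proof of Proposition~\ref{p:auxiliary}}\label{s:auxiliary}

\subsection{Moving one leg past another}

\subsubsection{Residues of morphisms}\label{sss:residues}
Let $S$ be a smooth variety and $\Delta\subset S$ a smooth divisor. On a stack over $S$, let $i$ and $j$ denote the inclusions of the parts over $\Delta$ and $S\setminus\Delta$. Let $\cF',\cF''$ be complexes that are universally locally acyclic over $S$. Then the class of $\Delta$ identifies $i^!\cF''$ with $i^*\cF''(-1)[-2]$. So a morphism $\beta:j^*\cF'\to j^*\cF''$ has a residue
\[
\Res\beta:\ i^*\cF'\to i^*Rj_*j^*\cF''\to i^!\cF''[1]=i^*\cF''(-1)[-1].
\]
Its formation is compatible with composition with morphisms defined over all of $S$, with smooth pullback, and with restriction to curves in $S$ transversal to $\Delta$. It is also compatible with direct image with compact supports to $S$, provided that the direct images have ind-lisse cohomology. The usual residue of a class in $H^1$ of a curve is the special case $\cF'=\Ql[-1]$.

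\subsubsection{The operator $\Omega$}
Consider the local Hecke stack over $X^2$ with legs $x,z$, and let $\Delta$ be the diagonal. Set $\cF:=\cS_{V\boxtimes V^*}$. Let $\cF'$ be the convolution of $\cS_V^\times$ at $x$ followed by $\cS_{V^*}$ at $z$. Let $\cF''$ be the convolution in the opposite order. Each of them is an extension of $\cF(-1)[-1]$ by $\cF$. Outside $\Delta$ there is a canonical isomorphism $\beta:j^*\cF'\to j^*\cF''$ of extensions.

In the perverse $t$-structure relative to $\Delta$, the source of $\Res\beta$ lies in degrees $0,1$ and the target lies in degrees $1,2$. So $\Res\beta$ factors uniquely as
\begin{equation}\label{e:Omega}
i^*\cF'\to i^*\cF(-1)[-1]\xrightarrow{\ \Omega\ }i^*\cF(-1)[-1]\to i^*\cF''(-1)[-1].
\end{equation}
By geometric Satake, $\Omega$ is an $\LG$-equivariant endomorphism of $V\otimes V^*$.

\subsection{Proof of Proposition~\ref{p:auxiliary}(i)}
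The statement is \'etale local on $X_k$, so we can assume that $G$ is split. We pull everything back to the Beilinson--Drinfeld Grassmannian over $X^2$ and use the weight functors of \cite{MV}. Up to a shift and a twist, which we omit, direct image with compact supports from the semi-infinite orbit $S_\nu$ takes $\cF$ to the constant sheaf on $X^2$ with fiber $(V\otimes V^*)(\nu)$.

Fix a weight $\mu$ of $V^*$ and take $\nu=\chi+\mu$. In each of the two convolution spaces, the preimage of $S_\nu$ is stratified according to the weights of the modifications at $x$ and $z$. Consider the stratum where these weights are $\chi$ and $\mu$. Since $\chi$ is the highest weight of $V$, this stratum is open in the support when $x$ comes first, and closed when $z$ comes first.

On this stratum the bundles are reduced to the Borel subgroup, so $\cL$ can be computed from the associated torsors under the maximal torus. Hence $\cL$ is pulled back from a line bundle on $X^2$. We call this bundle $\cN'$ for the first order and $\cN''$ for the second. Up to a common inversion, $\cN'$ is the product over all roots $\alpha$ of the relative determinants of
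\[
\cO\bigl((\alpha,\chi)x\bigr)\quad\text{and}\quad\cO ,
\]
while $\cN''$ is the product of the relative determinants of
\[
\cO\bigl((\alpha,\chi)x+(\alpha,\mu)z\bigr)\quad\text{and}\quad\cO\bigl((\alpha,\mu)z\bigr).
\]
Twisting a pair of lattices of relative length $n$ at $x$ by a line bundle multiplies their relative determinant by the $n$-th power of the fiber of that bundle at $x$. So the canonical isomorphism between $\cN'$ and $\cN''$ outside $\Delta$ has order $\pm\sum_\alpha(\alpha,\chi)(\alpha,\mu)$ along $\Delta$, with a sign independent of $\mu$.

Let $\varpi',\varpi''$ be the projections from the $\BG_m$-torsors of $\cN',\cN''$. Write $\cF'_\nu$ and $\cF''_\nu$ for the direct images with compact supports from $S_\nu$. The open and the closed stratum give the outer arrows in
\[
V(\chi)\otimes V^*(\mu)\otimes R\varpi'_*\Ql\to\cF'_\nu\overset{\beta}{\dashrightarrow}\cF''_\nu\to V(\chi)\otimes V^*(\mu)\otimes R\varpi''_*\Ql .
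\]
On cohomology sheaves, these arrows are the inclusion of $V(\chi)\otimes V^*(\mu)$ into $(V\otimes V^*)(\nu)$ and the projection onto it; this can be checked outside $\Delta$, where it is clear. The whole composition is induced by the rational isomorphism between $\cN'$ and $\cN''$. So its residue is multiplication by the order of this isomorphism along $\Delta$, up to a universal sign. Comparing with \eqref{e:Omega}, we see that the composition in (i) acts on $V(\chi)\otimes V^*(\mu)$ by $\pm\sum_\alpha(\alpha,\chi)(\alpha,\mu)$. This is the required formula. \qed

\subsection{Proof of Proposition~\ref{p:auxiliary}(ii)}
Let $n=\deg u$, and let $\bar u_0,\dots,\bar u_{n-1}$ be the successive Frobenius translates of a geometric point of $u$. We write out (G3) for the operator $T_{V^*,u}$ on $K^\times$, keeping track of the order of the modifications.

First one creates legs $z,z'$ at $\bar u_0$, so that the order is $(z,z',x,y)$. Then the following step is repeated $n$ times. The partial Frobenius of $z$ moves $z$ to the next translate and changes the order to $(z',x,y,z)$. After that, $z$ is returned to the front by moving it past $y$, $x$, and $z'$. Finally, one annihilates $z$ and $z'$.

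All these operations are compatible with the triangles coming from \eqref{e:triangle}. Except for the passage of $z$ past $x$, none of them changes the modification at $x$, so they are defined for all $x\in X_{\bar F}$. The passage past $x$ is induced by $\beta$, and it is defined for $x\ne z$. Thus $T_{V^*,u}$ is a composition of morphisms of complexes with ind-lisse cohomology, exactly one of which fails to be defined at a given point $\bar u_i$. By \S\ref{sss:residues}, the residue of $T_{V^*,u}$ at $\bar u_i$ is obtained by replacing that one morphism with \eqref{e:Omega}.

Since $X$ is affine, $\hat a$ lifts to a class $\tilde a\in H^1(X_{\bar F},K^\times)$, and this class is defined at the points $\bar u_i$. So the residue of $t_u\tilde a$ at $\bar u_i$ is the result of applying the residue of $T_{V^*,u}$ to the stalk of $\tilde a$. By the factorization \eqref{e:Omega}, it depends only on the image $a$ of this stalk in $H^0(-1)$. It is the image in $\hat H^0$ of the vector obtained from $a$ by the excursion just described, performed on $K$, with $\Omega$ inserted at the moment when $z=x=\bar u_i$.

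Use (G1) to identify the stalks involved with the generic stalk. The powers of the partial Frobenius before and after the insertion of $\Omega$ become elements $\gamma',\gamma''\in W$ acting on the leg $z$, and their product is a Frobenius element at $u$. So the vector in question is $\Psi(a)$. Applying $\lambda$ gives the residue of $\kappa_{u,\lambda}(\hat a)$. \qed

\begin{thebibliography}{BZSV}

\bibitem[AR]{AR} \emph{The unramified Arthur--Ramanujan conjecture}, preprint, arXiv:2612.29494.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis, and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[DK]{DK} V.~Drinfeld and K.~S.~Kedlaya, \emph{Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. \textbf{13} (2017), 131--192.

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FYZ]{FYZ} T.~Feng, Z.~Yun, and W.~Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, preprint.

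\bibitem[GL]{GL} A.~Genestier and V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.

\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[LW]{LW} S.~Liu and Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions}, preprint.

\bibitem[LZ]{LZ} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. (2) \textbf{166} (2007), 95--143.

\bibitem[O1]{O1} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, September 2026, \texttt{github.com/openai/math}.

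\bibitem[O2]{O2} OpenAI, \emph{Global Arthur enhancements of cuspidal excursion parameters}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[VLa]{VLa} V.~Lafforgue, \emph{Estim\'ees pour les valuations $p$-adiques des valeurs propres des op\'erateurs de Hecke}, Bull. Soc. Math. France \textbf{139} (2011), 455--477.

\bibitem[VLa2]{VLa2} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018), 719--891.

\bibitem[Wa]{Wa} Z.~Wang, \emph{Diagonal cycles on shtukas and the adjoint $L$-function}, preprint.

\bibitem[X1]{X1} C.~Xue, \emph{Finiteness of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, arXiv:1811.09513.

\bibitem[X2]{X2} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[XZ]{XZ} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

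\end{thebibliography}

\end{document}
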